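\documentclass[a4paper,11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\HH}{\mathcal H}
\newcommand{\GG}{\mathcal G}
\newcommand{\px}{\langle x\rangle}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}

\title{\bf Unavoidable algebraic decay for solutions\\ of the three-dimensional Navier--Stokes equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the behaviour at spatial infinity of finite energy solutions of the Navier--Stokes equations in $\R^3$. In even dimension there are non-zero solutions whose velocity has Gaussian decay at all times. We show that they have no three-dimensional counterpart. If the initial vorticity is non-zero and decays exponentially, then the velocity has a non-zero asymptotic term of order $|x|^{-\ell-2}$ at all times after the last singularity (at all positive times, if there is none), apart from a discrete set. The energy also has an exact algebraic rate of decay, and this rate bounds $\ell$. No smallness, symmetry or non-degeneracy is assumed. The proof finds a non-polynomial homogeneous term in the Fourier transform of the large time profile, or else in that of the pressure generated by this profile.
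\end{abstract}

\section{Introduction}

This paper is concerned with the question whether a viscous incompressible flow in three dimensions can remain localized. We consider
\begin{equation}\label{NS}
\partial_tu-\Delta u+u\cdot\nabla u+\nabla p=0,\qquad \dv u=0,\qquad u(0)=u_0,
\end{equation}
for $x\in\R^3$, $t>0$. In terms of the vorticity $\omega=\curl u$ the system reads
\begin{equation}\label{vort}
\partial_t\omega-\Delta\omega=\curl(u\times\omega),\qquad
\hat u(\xi)=i|\xi|^{-2}\,\xi\times\hat\omega(\xi),
\end{equation}
where $\hat u(\xi)=\int e^{-ix\cdot\xi}u(x)\,dx$. The first equation in \eqref{vort} preserves rapid and exponential decay of $\omega$. The multiplier in the second one is singular at $\xi=0$, and for this reason $u$ usually decays only algebraically, even when $u_0$ has compact support.

Dobrokhotov and Shafarevich \cite{DS} found that a velocity field which is $o(|x|^{-4})$ during a time interval must satisfy
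\begin{equation}\label{orth}
\sum_{a,b=1}^3\int_{\R^3}u_au_b\,\partial_a\partial_bh\,dx=0
\end{equation}
for all harmonic polynomials $h$ of degree two. Faster decay imposes the same relations in higher degree. Brandolese and Meyer \cite{BM} deduced that generic localized flows spread instantaneously. Asymptotic profiles and pointwise lower bounds are given in \cite{BV}, and higher order expansions in \cite{KR,MT}. The lower bounds for the energy in \cite{S,MS,GW} are of the same nature. In all these results the lower bound holds under the assumption that some coefficient does not vanish.

The coefficients can vanish. In the plane, radial vortices of zero circulation satisfy \eqref{orth} for every $h$ and may have Gaussian decay for all time. Similar solutions exist in every even dimension, cf.\ \cite{S,SSS}. In $\R^3$ the relations \eqref{orth} can all hold at a given instant, as the compactly supported steady Euler flows of Gavrilov \cite{G} show. Brandolese \cite{B} used finite rotation groups to keep the first of them valid for all time, and reached the rate $|x|^{-8}$ with the icosahedral group. This left the question whether the localized flows of even dimension have an analogue in $\R^3$; see \cite{BM,B} and the survey \cite{BS}. We know of no earlier example, and of no earlier result that excludes one. Here we give a negative answer for all data with exponentially decaying vorticity.

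The link between singular symbols and algebraic decay is the theme of the work of Cappiello, Gramchev and Rodino \cite{CGR} on semilinear equations $p(D)u=F(u)$. They split the symbol into homogeneous terms and show that the polynomial ones leave no trace at infinity, the decay being governed by the first non-polynomial term. Weights are moved through the equation by commutators, and the nonlinearity supplies the gain in a bootstrap. We do not use their theorem, but a similar distinction appears in the large time profile of $u$, whose Fourier transform is a Gaussian times a homogeneous function. If this function is not a polynomial, the tail is already there. If it is a polynomial, we prove that the profile violates \eqref{orth}. This last fact is the main new point, and it depends on a parity property of vector spherical harmonics in $\R^3$.

Let us fix the class of solutions. By a \emph{Leray solution} we mean a global Leray--Hopf solution of \eqref{NS} which satisfies the strong energy inequality and the local energy inequality of \cite{CKN}. One exists for every divergence-free $u_0\in L^2$. It is eventually regular \cite{L}: there is a least $T\ge0$ such that $u\in C((T,\infty);H^m)$ for all $m$. We have $T=0$ when no singularity occurs, for instance for small data. We write $\|\cdot\|_p$ for the $L^p$ norm, $\|\cdot\|=\|\cdot\|_2$ and $\px=(1+|x|^2)^{1/2}$. The space of complex harmonic polynomials which are homogeneous of degree $j$ is denoted by $\HH_j$.

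We can now state the result.

\begin{theorem}\label{main}
Let $u_0\in L^2(\R^3)$ be divergence-free and non-zero, and suppose that $\omega_0=\curl u_0$ satisfies $\px^m\omega_0\in L^2$ for all $m$. Let $u$ be a Leray solution with datum $u_0$. Assume one of the following conditions:
\begin{itemize}
\item[\rm(a)] $e^{\delta|x|}\omega_0\in L^2$ for some $\delta>0$;
\item[\rm(b)] $\limsup_{t\to\infty}t^N\|u(t)\|>0$ for some $N$.
\end{itemize}
Then there are integers $k\ge0$ and $\ell$, with
\begin{equation}\label{lk}
1\le\ell\le\max\{1,2k\},
\end{equation}
and a set $E$ without accumulation points in $(T,\infty)$, such that
\begin{equation}\label{energy}
\lim_{t\to\infty}t^{3/4+k/2}\|u(t)\|\in(0,\infty)
\end{equation}
and, for every $t\in(T,\infty)\setminus E$,
\begin{equation}\label{tail}
u(x,t)=\nabla\frac{H(x,t)}{|x|^{2\ell+1}}+O(|x|^{-\ell-3}),\qquad |x|\to\infty,
\end{equation}
with $0\ne H(\cdot,t)\in\HH_\ell$.
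\end{theorem}

For $t$ as in \eqref{tail}, the function $\px^\gamma u(t)$ belongs to $L^2$ if and only if $\gamma<\ell+1/2$. Condition (a) holds for all $C_0^\infty$ data and all Gaussian data. For such data no non-zero Leray solution is rapidly decreasing at all times, and a globally regular one is not rapidly decreasing on any time interval, however short. Inequality \eqref{lk} says that fast decay in space is possible only together with fast decay in time.

The theorem has two limits. If singularities do occur, it says nothing about $t\le T$. It also leaves undecided the flows for which both (a) and (b) fail: a rapidly decreasing flow, if one exists, must be of this kind. In Section 2 we show that (a) cannot be replaced by the decay $e^{-|x|^\gamma}$, $\gamma<1$, as far as \eqref{energy} is concerned. Section 3 contains the estimates and identities that we need, and Section 4 the proof of Theorem \ref{main}.

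\section{Examples}

We test the role of the dimension and of the exponential weight in Theorem \ref{main}.

\medskip\noindent
\textbf{Even dimensions.} Let $J$ be an orthogonal skew-symmetric matrix on $\R^{2m}$ and put
$$u(x,t)=g\,Jx,\qquad g=(1+t)^{-m-1}e^{-|x|^2/4(1+t)}.$$
This field is divergence-free and solves the heat equation, and $u\cdot\nabla u=-g^2x$ is a gradient. Hence $u$ solves the Navier--Stokes equations and has Gaussian decay at all times. These are the examples mentioned in the Introduction. They show that the analogue of \eqref{tail} is false in every even dimension.

\medskip\noindent
\textbf{Subexponential weights.} The next example is a stable manifold construction, in the spirit of \cite{GW}.

\begin{theorem}\label{sharp}
For every $\gamma\in(0,1)$ there is a non-zero Leray solution in $\R^3$, with $T=0$, such that
$$|\omega(x,t)|\le Ce^{-t-|x|^\gamma},\qquad \|u(t)\|\le Ce^{-t},\qquad t\ge0 .$$
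\end{theorem}

\begin{proof}
Let $\mathcal A$ be the convolution algebra $L^1(e^{|x|^\gamma}dx)$. We identify Fourier multipliers with their kernels. The weight is submultiplicative, so $\mathcal A$ acts boundedly on fields with the norm $\|\omega\|_X=\sup e^{|x|^\gamma}|\omega|$. The weight is also subexponential, so by Gelfand's theory the spectral radius of an element of $\mathcal A$ is the supremum of the modulus of its symbol. Moreover $\mathcal A$ contains the multipliers whose symbol has compact support and is of Gevrey order less than $1/\gamma$.

Choose radial cut-offs $\psi_1,\psi,\psi_2$ of this class, with values in $[0,1]$. We take them equal to $1$ for $|\xi|^2\le1.3$, $4/3$, $5/3$ and equal to $0$ for $|\xi|^2\ge4/3$, $5/3$, $1.7$ respectively. The spectral radii of $(1-\psi_1(D))e^{\Delta}$ and $\psi_2(D)e^{-\Delta}$ are at most $e^{-1.3}$ and $e^{1.7}$. We have $(1-\psi)(1-\psi_1)=1-\psi$ and $\psi\psi_2=\psi$. Hence, splitting $s>0$ into an integer and a bounded part, we get for $|\alpha|\le1$
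$$\|\partial^\alpha(1-\psi(D))e^{s\Delta}\|_{\mathcal A}\le Cs^{-|\alpha|/2}e^{-5s/4},\qquad
\|\partial^\alpha\psi(D)e^{-s\Delta}\|_{\mathcal A}\le Ce^{7s/4}.$$
Let $f\ne0$ be a real divergence-free field, with $\hat f$ in the same Gevrey class and compactly supported in $|\xi|^2\ge2$. Setting $F=u\times\omega$, with $u$ given by \eqref{vort}, consider the equation
\begin{multline*}
\omega(t)=e^{t\Delta}f+\int_0^t(1-\psi(D))e^{(t-s)\Delta}\curl F(s)\,ds\\
-\int_t^\infty\psi(D)e^{(t-s)\Delta}\curl F(s)\,ds .
\end{multline*}
Since $\|u\|+\|u\|_\infty\le C\|\omega\|_X$, we have $\|F\|_X\le C\|\omega\|_X^2$. By the bounds above, the two integrals define bounded quadratic maps on divergence-free fields with the norm $\sup_te^t\|\omega(t)\|_X$. For small $f$ the contraction principle gives a solution $\omega=e^{t\Delta}f+O(\|f\|_X^2)$, which is non-zero if $f$ is a sufficiently small multiple of a fixed field. It solves \eqref{vort}. The corresponding velocity is a bounded finite energy solution of \eqref{NS}, hence a regular one.
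\end{proof}

\begin{remark}\label{stokes}
Rapidly decreasing solutions of the heat equation can satisfy all the relations \eqref{orth} at all times. Let $b\in C_0^\infty(0,\infty)$ be real and set
$$\hat v(\xi,t)=e^{-t|\xi|^2}b(|\xi|)\Big(i|\xi|\,\xi\times e_3+\sqrt{5/7}\;\xi\times(\xi\times e_3)\Big).$$
The field $v$ depends linearly and equivariantly on the vector $e_3$, so \eqref{orth} holds for $h\in\HH_j$, $j\ge3$, by the Clebsch--Gordan rule. For $j=2$, axial symmetry reduces \eqref{orth} to $3\|v_3\|^2=\|v\|^2$. After averaging over spheres this is the identity $3\cdot\frac57\cdot\frac8{15}=(1+\frac57)\cdot\frac23$.

The cancellation uses both terms in the bracket, and no power $b=|\xi|^j$ turns both of them into polynomials. Proposition \ref{profile} shows that this obstruction is general.
\end{remark}

\section{Weighted estimates and moment identities}

We begin by commuting weights with the vorticity equation.

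\begin{lemma}\label{weight}
Let $I$ be a compact interval, $\|u(t)\|_\infty\in L^2(I)$ and $f\in L^2(I;L^2)$. Let $\omega\in C(I;L^2)\cap L^2(I;H^1)$ solve $\partial_t\omega-\Delta\omega=\curl(u\times\omega)+f$. If $\phi(x)$ is bounded and Lipschitz, then $Z=e^\phi\omega$ satisfies
\begin{equation}\label{wineq}
\frac d{dt}\|Z\|^2\le3\big\||\nabla\phi|Z\big\|^2+2\|u\|_\infty^2\|Z\|^2+2\|e^\phi f\|\,\|Z\| .
\end{equation}
The integrated inequality holds for every Lipschitz $\phi\ge0$ such that $e^\phi f\in L^2(I;L^2)$ and $Z\in L^2$ at the initial time. In this case $\|Z\|$ is bounded on $I$.
\end{lemma}

\begin{proof}
Testing the equation with $e^{2\phi}\omega$ we obtain
\begin{multline*}
\frac12\frac d{dt}\|Z\|^2=-\|\nabla Z\|^2+\big\||\nabla\phi|Z\big\|^2\\
+\int(u\times Z)\cdot(\curl Z+\nabla\phi\times Z)\,dx+\int e^\phi f\cdot Z\,dx .
\end{multline*}
Since $\|\curl Z\|\le\|\nabla Z\|$, Young's inequality gives \eqref{wineq}. For unbounded $\phi$, apply it to $\min\{\phi,M\}$, use Gronwall's lemma and let $M\to\infty$.
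\end{proof}

The tail of the velocity is determined by the moments
$$m_h(\omega)=\int_{\R^3}\omega\cdot(\nabla h\times x)\,dx,\qquad h\in\HH_j .$$
The dot product is always understood to be bilinear. The components of $\nabla h\times x$ belong to $\HH_j$, and
\begin{equation}\label{curlh}
\curl(\nabla h\times x)=(j+1)\nabla h .
\end{equation}
The following multipole expansion is classical.

\begin{lemma}\label{multipole}
Let $\omega\in\mathcal S(\R^3)$ be divergence-free and let $u$ be given by \eqref{vort}. There are $H_j\in\HH_j$ such that, for every $N$,
$$u(x)=\sum_{j=1}^N\nabla\frac{H_j(x)}{|x|^{2j+1}}+O(|x|^{-N-3}).$$
Moreover $H_j=0$ if and only if $m_h(\omega)=0$ for all $h\in\HH_j$.
\end{lemma}

\begin{proof}
Use the expansion $|x-y|^{-1}=\sum_jZ_j(x,y)|x|^{-2j-1}$, in which the zonal harmonics $Z_j(x,\cdot)$ span $\HH_j$. It yields an asymptotic expansion of the Newtonian potential of $\omega$ which can be differentiated. Thus $u\sim\sum_{j\ge0}U_j$, with $U_j$ homogeneous of degree $-j-2$. Away from the origin $U_j$ is free of divergence and of curl, so $U_j=-(j+1)^{-1}\nabla(x\cdot U_j)$.

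The function $x\cdot u$ tends to zero at infinity and $-\Delta(x\cdot u)=x\cdot\curl\omega$. Therefore
$$x\cdot U_j=\frac1{4\pi|x|^{2j+1}}\int Z_j(x,y)\,y\cdot\curl\omega(y)\,dy=\frac{m_{Z_j(x,\cdot)}(\omega)}{4\pi|x|^{2j+1}} .$$
This vanishes for $j=0$, and the assertions follow.
\end{proof}

\begin{lemma}\label{analytic}
Let $u$ be a Leray solution such that $\px^m\omega(t)\in L^2$ for all $m$ and all $t>T$. For $h\in\HH_j$ the function $t\mapsto m_h(\omega(t))$ is real analytic on $(T,\infty)$, and
\begin{equation}\label{mdot}
\frac d{dt}m_h(\omega(t))=(j+1)\int(u\times\omega)\cdot\nabla h\,dx .
\end{equation}
\end{lemma}

\begin{proof}
By Lemma \ref{weight} the weighted norms of $\omega$ are locally bounded in time. We may then test \eqref{vort} with the harmonic field $\nabla h\times x$, and \eqref{curlh} gives \eqref{mdot}.

Fix $t_1>T$. We recall the time analyticity of strong solutions, cf.\ \cite{M}, which follows from Picard iteration with complex times. For $t_0<t_1$ close to $t_1$, $u$ extends to a bounded holomorphic $H^2$-valued solution in a sector $\{t_0+se^{i\theta}:0<s<s_0,\ |\theta|<\pi/4\}$ containing $t_1$. Repeat the proof of Lemma \ref{weight} along the rays of the sector, testing with $e^{2\phi}\bar\omega$. We get
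$$\frac12\frac d{ds}\|Z\|^2\le-\cos\theta\,\|\nabla Z\|^2+Ca\|Z\|\,\|\nabla Z\|+Ca^2\|Z\|^2,\qquad a=\|\nabla\phi\|_\infty+\|u\|_\infty .$$
Hence each norm $\|\px^m\omega\|$ is bounded in the sector. The integrals over $|x|<R$ which approximate $m_h(\omega(t))$ are holomorphic in $t$, and they converge uniformly as $R\to\infty$.
\end{proof}

If $v\in\mathcal S$ is divergence-free and $h$ is harmonic, the identity $v\times\curl v=\frac12\nabla(v\cdot v)-v\cdot\nabla v$ gives
\begin{equation}\label{stress}
\int(v\times\curl v)\cdot\nabla h\,dx=\sum_{a,b}\int v_av_b\,\partial_a\partial_bh\,dx .
\end{equation}
This connects \eqref{mdot} with \eqref{orth}. We come to the central statement of the paper.

\begin{proposition}\label{profile}
Let $Q\ne0$ be a vector of homogeneous polynomials of degree $n$ on $\R^3$, with $\xi\cdot Q(\xi)=0$. Define $W$ and $v$ by
$$\hat W=Q(\xi)e^{-|\xi|^2},\qquad \hat v=i|\xi|^{-2}\xi\times\hat W .$$
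Then $n\ge1$, and at least one of the following holds:
\begin{itemize}
\item[\rm(i)] $m_h(W)\ne0$ for some $h\in\HH_n$;
\item[\rm(ii)] $\int(v\times W)\cdot\nabla h\,dx\ne0$ for some $h\in\HH_{2L}$, with $1\le L\le n-1$.
\end{itemize}
\end{proposition}

\begin{proof}
Clearly $n\ge1$. The field $Q$ is tangent to the unit sphere $S$, so that $Q=\nabla_Sa+\xi\times\nabla_Sb$ on $S$, with $\Delta_Sa=\dv Q$ and $\Delta_Sb=\xi\cdot\curl Q$. The right-hand sides are homogeneous polynomials of degrees $n-1$ and $n$. Hence, apart from constants, $a$ contains only spherical harmonics of degrees $n-1,n-3,\dots$, and $b$ only those of degrees $n,n-2,\dots$ It follows that $Q=\sum_{j=1}^nQ^{(j)}$, where
\begin{equation}\label{dec}
Q^{(j)}=\begin{cases}|\xi|^{n-j}\,\xi\times\nabla Y_j,& n-j\text{ even},\\
|\xi|^{n-j-1}\,\xi\times(\xi\times\nabla Y_j),& n-j\text{ odd},\end{cases}\qquad Y_j\in\HH_j .
\end{equation}
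The essential point is that each degree $j$ occurs with only one of the two types. The corresponding term of $e^{|\xi|^2}\hat v$ is
\begin{equation}\label{decv}
i|\xi|^{n-j-2}\,\xi\times(\xi\times\nabla Y_j)\quad(n-j\text{ even}),\qquad
-i|\xi|^{n-j-1}\,\xi\times\nabla Y_j\quad(n-j\text{ odd}).
\end{equation}
It is a polynomial whenever $j<n$.

Suppose first that $Y_n\ne0$. The term $j=n$ of $W$ is a non-zero multiple of $e^{-|x|^2/4}x\times\nabla Y_n$, and its moment with $h=\overline{Y_n}$ is non-zero. The terms $j<n$ do not contribute to this moment, since a rotation invariant bilinear form on $\HH_j\times\HH_n$ vanishes. So (i) holds.

Suppose now that $Y_n=0$, and let $L\le n-1$ be the largest index with $Y_L\ne0$. Then $v\in\mathcal S$. Apply the Hecke--Bochner formula \cite[Ch.~IV]{SW} to \eqref{decv} and absorb non-zero constants in the $Y_j$. We obtain $v=\sum_{j=1}^LB_j[Y_j]$, where
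$$B_j[Y]=\begin{cases}g_j(r)\,x\times\nabla Y,& n-j\text{ odd},\\
\curl\big(g_j(r)\,x\times\nabla Y\big),& n-j\text{ even}.\end{cases}$$
Here $r=|x|$, and $g_j$ is a real, non-zero, radial Schwartz function which does not depend on $Y$. Consider the rotation invariant trilinear forms
$$\mathcal T_{jj'}(Y,Y',h)=\sum_{a,b}\int B_j[Y]_a\,B_{j'}[Y']_b\,\partial_a\partial_bh\,dx
\quad\text{on }\HH_j\times\HH_{j'}\times\HH_{2L}.$$
By the Clebsch--Gordan rule, $\mathcal T_{jj'}=0$ if $j+j'<2L$, and the invariant forms on $\HH_L\times\HH_L\times\HH_{2L}$ make up a space of dimension one. Using \eqref{stress}, we find a constant $c$ such that
\begin{equation}\label{top}
\mathcal T_{LL}(Y,Y',h)=c\int_SYY'h,\qquad
\int(v\times W)\cdot\nabla h\,dx=c\int_SY_L^2\,h,\qquad h\in\HH_{2L}.
\end{equation}

To see that $c\ne0$, let $w=x_1+ix_2$ and $e=(1,i,0)$, and take $Y=Y'=w^L$, $h=\bar w^{2L}$. Then $\nabla Y=Lw^{L-1}e$ and $\partial_a\partial_bh=2L(2L-1)\bar w^{2L-2}\bar e_a\bar e_b$. Write $g=g_L$. We have $e\times\bar e=(0,0,-2i)$ and, by \eqref{curlh},
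$$\curl(g\,x\times\nabla Y)=-(L+1)g\nabla Y+r^{-1}g'\,(LYx-r^2\nabla Y).$$
Therefore $\bar e\cdot B_L[w^L]=Lw^{L-1}\varphi$, where
$$\varphi=\begin{cases}-2ix_3\,g,& n-L\text{ odd},\\
-2(L+1)g+r^{-1}g'\,(|w|^2-2r^2),& n-L\text{ even}.\end{cases}$$
In the first case $\varphi$ is purely imaginary, and in the second it is real. It is not identically zero: in the second case, varying $|w|$ at fixed $r$ would give $g'=0$ and then $g=0$. Hence
$$\mathcal T_{LL}(w^L,w^L,\bar w^{2L})=2L^3(2L-1)\int\varphi^2|w|^{4L-4}\,dx\ne0,$$
and $c\ne0$.

If (ii) failed, \eqref{top} would show that $Y_L^2$ has no component in $\HH_{2L}$, which means that $|x|^2$ divides $Y_L^2$. The polynomial $|x|^2$ is irreducible in $\mathbb C[x_1,x_2,x_3]$, so it would divide $Y_L$. This is impossible for a non-zero harmonic polynomial.
\end{proof}

Finally we need a Carleman inequality in self-similar variables, of the type used for the heat operator in \cite{E}. Let $\GG=L^2(\R^3,e^{|y|^2/4}dy)$ and $A=-\Delta-\frac12y\cdot\nabla$. It is known \cite{EK} that $A$ is self-adjoint on $\GG$, that it has a complete system of eigenfunctions with eigenvalues $\frac32,2,\frac52,\dots$, and that
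$$\|A^{1/2}f\|_\GG=\|\nabla f\|_\GG\ge\tfrac14\big\||y|f\big\|_\GG .$$
By duality it follows that
\begin{equation}\label{dual}
\|A^{-1/2}f\|_\GG+\|A^{-1/2}\partial_jf\|_\GG\le C\|f\|_\GG .
\end{equation}

\begin{lemma}\label{carleman}
Let $\mu\ge1$, $\mu\in\frac14+\frac12\N$. If $f(\tau)$ is a $C^1$ function with values in the domain of $A$ and $e^{\mu\tau}f\in L^2(\R;\GG)$, then
$$\int_\R e^{2\mu\tau}\|f\|_\GG^2\,d\tau\le32\mu\int_\R e^{2\mu\tau}\|A^{-1/2}(f'+Af)\|_\GG^2\,d\tau .$$
\end{lemma}

\begin{proof}
Expand $e^{\mu\tau}f$ in eigenfunctions and take the Fourier transform in $\tau$. It is then enough to check that $(\lambda-\mu)^2\ge\lambda/(32\mu)$ for each eigenvalue $\lambda$. For $\lambda\le2\mu$ this follows from $|\lambda-\mu|\ge1/4$, and for $\lambda>2\mu$ from $\lambda-\mu\ge\lambda/2$.
\end{proof}

\section{Proof of the main result}

We shall use the following known facts about a Leray solution with $u_0\in H^1$, a condition implied by the assumptions of Theorem \ref{main}. A general reference is \cite{LR}.

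\begin{itemize}
\item[(L1)] On some interval $[0,t_1]$ the solution is strong, that is $u\in C([0,t_1];H^1)\cap L^2(0,t_1;H^2)$, and $u(t)$ is real analytic in $x$ for $0<t\le t_1$.
\item[(L2)] For $t\ge t_*:=T+1$ we have $\|u(t)\|_\infty\le Ct^{-3/4}$ and $\|u(t)\|_{H^m}\le C_m$ for all $m$, cf.\ \cite{L}.
\item[(L3)] Given $0<t'<t''$, there is $R$ such that $u$ and each of its spatial derivatives are bounded on $\{|x|>R\}\times[t',t'']$. This follows from the $\ve$-regularity theorem of \cite{CKN}, cf.\ \cite{ESS}.
\item[(L4)] If $\omega(t'')=0$, then $\omega=0$ in the region described in (L3). This is the backward uniqueness theorem of \cite{ESS}, applied to the inequality $|\partial_t\omega-\Delta\omega|\le C(|\omega|+|\nabla\omega|)$.
\end{itemize}

A preliminary lemma carries the assumptions past the possible singular times.

\begin{lemma}\label{prelim}
Under the assumptions of Theorem \ref{main}, $\omega(t)$ is a non-zero Schwartz field for every $t>T$. For $t\ge s\ge t_*$ and all $m$ we have
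\begin{equation}\label{poly}
\|\omega(t)\|\le C\|\omega(s)\|,\qquad \|\langle x/\sqrt t\,\rangle^m\omega(t)\|\le C_m .
\end{equation}
If {\rm(a)} holds, then also
\begin{equation}\label{expo}
\|e^{\rho|x|}\omega(t)\|\le Ce^{3\rho^2t/2},\qquad 0\le\rho\le\delta,\quad t\ge t_* .
\end{equation}
\end{lemma}

\begin{proof}
Let $\phi=m\log\px$ or, in case (a), $\phi=\delta|x|$. By (L1) and Lemma \ref{weight}, $e^\phi\omega(t)\in L^2$ on $[0,t_1]$. Decreasing $t_1$, we may assume that $u(t_1)\ne0$.

Let $t''>\max\{T,t_1\}$ and let $R$ be given by (L3) with $t'=t_1/2$. Take a smooth function $\chi$ which vanishes for $|x|\le R+1$ and equals $1$ for $|x|\ge R+2$. On $[t_1,t'']$ the field $\chi\omega$ solves the equation of Lemma \ref{weight}, with the bounded coefficient $u1_{|x|>R}$ and a bounded source of compact support. Since $\chi\omega\in L^2((t_1,t'')\times\R^3)$, linear parabolic theory places it in the class required there. Hence $e^\phi\omega(t'')\in L^2$. If $\omega(t'')$ were zero, then (L4) and analyticity in $x$ would give $\omega(t_1)=0$, contrary to the choice of $t_1$. For $T<t\le t_1$ the same conclusions follow from (L1) and a smaller choice of $t_1$. Interpolation with the $H^m$ norms shows that $\omega(t)\in\mathcal S$ for $t>T$.

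By (L2), $\|u\|_\infty^2$ is integrable on $[t_*,\infty)$. Thus \eqref{wineq} with $\phi=0$ and with $\phi=\rho|x|$ gives the first bound in \eqref{poly} and the bound \eqref{expo}. With $\phi=m\log\px$ the commutator term loses one power of the weight:
$$\frac d{dt}\|\px^m\omega\|^2\le3m^2\|\px^{m-1}\omega\|^2+2\|u\|_\infty^2\|\px^m\omega\|^2 .$$
By induction $\|\px^m\omega(t)\|^2\le C_mt^m$, which gives the second bound in \eqref{poly}.
\end{proof}

\noindent\textit{Proof of Theorem \ref{main}.} Put $F=u\times\omega$ and
$$\beta=\sup\{b:\ \|\omega(t)\|=O(t^{-b})\}\in[0,\infty].$$
By \eqref{poly} and H\"older's inequality,
\begin{equation}\label{allm}
\|\langle x/\sqrt t\,\rangle^m\omega(t)\|=O(t^{-b})\qquad\text{for all } m \text{ and all } b<\beta .
\end{equation}
The Sobolev and Gagliardo--Nirenberg inequalities, together with (L2), give
\begin{equation}\label{sob}
\|u\|\le C\|\omega\|_{6/5},\qquad \|u\|_\infty\le C\|u\|^{1/2}\|u\|_{H^3}^{1/2}\le C\|u\|^{1/2}\qquad(t\ge t_*).
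\end{equation}
We shall also use Duhamel's formula in the form
\begin{equation}\label{duh}
e^{t|\xi|^2}\hat\omega(t,\xi)=e^{t_*|\xi|^2}\hat\omega(t_*,\xi)+\int_{t_*}^t\Psi(s,\xi)\,ds,\qquad
\Psi(s,\xi)=e^{s\xi\cdot\xi}\,i\xi\times\hat F(s,\xi).
\end{equation}
The proof has three steps. The first two show that $\beta$ is finite. The third extracts the profile and applies Proposition \ref{profile}.

\medskip\noindent
\textbf{First step.} Suppose that $\beta=\infty$. By \eqref{allm} and \eqref{sob}, $\|u\|$ and $\|u\|_\infty$ decay faster than any power of $t$. This contradicts (b), so (a) holds. We claim that
\begin{equation}\label{expdecay}
\|\omega(t)\|=O(e^{-\kappa t})\qquad\text{for some }\kappa>0 .
\end{equation}
For $0\le r\le5\delta t$, the estimate \eqref{expo} with $\rho=r/(5t)$ gives
\begin{equation}\label{gtail}
\int_{|x|\ge r}|\omega|^2dx\le Ce^{-7r^2/(25t)} .
\end{equation}
Since $\frac4{15}<\frac7{25}$, integration in $r$ yields
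\begin{equation}\label{gauss}
\int_{|x|\le5\delta t}e^{4|x|^2/(15t)}|\omega|^2dx\le C .
\end{equation}
Let $\chi(x,t)=\chi_0(|x|/\delta t)$, where $\chi_0$ is smooth, equal to $1$ on $[0,4]$ and to $0$ on $[5,\infty)$. Set
$$z(y,\tau)=(\chi\omega)(x,t),\qquad y=x/\sqrt t,\quad \tau=\log t .$$
By \eqref{gauss} and H\"older's inequality, $\|z\|_\GG^2\le C\|\omega\|^{1/8}$. Hence $e^{\mu\tau}\|z\|_\GG$ is bounded for every $\mu$ as $\tau\to\infty$. Moreover
$$z'+Az=t(\partial_t-\Delta_x)(\chi\omega)=\sqrt t\,\curl_y(u\times z)+\mathcal R,$$
$$\mathcal R=t\Big((\partial_t\chi+\Delta_x\chi)\,\omega-2\sum_j\partial_{x_j}(\omega\,\partial_{x_j}\chi)-\nabla_x\chi\times F\Big).$$
The remainder is supported in $4\delta t\le|x|\le5\delta t$. By \eqref{gauss}, the integral of $e^{|x|^2/4t}|\omega|^2$ over this shell is $O(e^{-4\delta^2t/15})$. Setting $c=\delta^2/8$ and using \eqref{dual}, we obtain
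\begin{equation}\label{zineq}
\|A^{-1/2}(z'+Az)\|_\GG\le C\sqrt t\,\|u\|_\infty\|z\|_\GG+Ce^{-ct}.
\end{equation}

Let $t_0=e^{\tau_0}$ be large and choose $\mu\in\frac14+\frac12\N$ with $ct_0-\frac12\le\mu\le ct_0$. Apply Lemma \ref{carleman} to $f=\vartheta(\tau-\tau_0)z$, where $\vartheta$ is smooth, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. The first term on the right of \eqref{zineq} is absorbed, because $\mu\sup_{t\ge t_0}t\|u\|_\infty^2\to0$ as $t_0\to\infty$. What remains is
$$\int e^{2\mu\tau}\|f\|_\GG^2\,d\tau\le C\mu\Big(e^{2\mu(\tau_0+1)}+\int_{\tau_0}^\infty e^{2\mu\tau-2ce^\tau}d\tau\Big)\le C\mu\,e^{2\mu(\tau_0+1)} .$$
In the last inequality we used $\mu\le ce^{\tau_0}$. It follows that
$$\int_{\tau_0+2}^{\tau_0+3}\|z\|_\GG^2\,d\tau\le C\mu e^{-2\mu}.$$
Together with \eqref{gtail} for $r=4\delta t$, this gives a time $t\in[e^2t_0,e^3t_0]$ at which $\|\omega(t)\|\le Ce^{-ct_0/2}$. By \eqref{poly} the same bound holds at the time $e^3t_0$. Since $t_0$ is arbitrary, \eqref{expdecay} is proved.

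\medskip\noindent
\textbf{Second step.} We show that (a) and \eqref{expdecay} are incompatible. Let $\Lambda\in(0,\infty]$ be the supremum of the $\kappa$ for which \eqref{expdecay} holds. Interpolating with \eqref{expo} and using \eqref{sob}, we find for each $\kappa<\Lambda$ some $\rho>0$ such that
\begin{equation}\label{kap}
\|u(t)\|+\|\omega(t)\|_1+\|e^{\rho|x|}\omega(t)\|=O(e^{-\kappa t}).
\end{equation}

First, $\Lambda$ is finite, by the Dirichlet quotient argument of \cite{BT}. Indeed $u(t)\ne0$ by Lemma \ref{prelim}, and $q=\|\nabla u\|^2/\|u\|^2$ satisfies
$$\tfrac12q'\|u\|^2=-\|\Delta u+qu\|^2+\int(u\cdot\nabla u)\cdot(\Delta u+qu)\,dx\le\tfrac14\|u\|_\infty^2\,q\,\|u\|^2 .$$
So $q$ is bounded on $[t_*,\infty)$. The energy identity $\frac d{dt}\|u\|^2=-2q\|u\|^2$ then gives $\|u(t)\|\ge C^{-1}e^{-Ct}$, and \eqref{kap} shows that $\Lambda<\infty$.

Now take $\kappa=7\Lambda/8$. By \eqref{kap} and \eqref{sob},
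$$\|e^{\rho|x|}F(t)\|_1=O(e^{-7\Lambda t/4}),\qquad \|F(t)\|=O(e^{-21\Lambda t/16}).$$
Since $|e^{s\xi\cdot\xi}|\le e^{s|\mathrm{Re}\,\xi|^2}$, the function
$$\Phi(\xi)=e^{t_*\xi\cdot\xi}\hat\omega(t_*,\xi)+\int_{t_*}^\infty\Psi(s,\xi)\,ds$$
is holomorphic in the convex set $\{|\mathrm{Re}\,\xi|^2<7\Lambda/4,\ |\mathrm{Im}\,\xi|<\rho\}$. For real $\xi$ with $|\xi|^2<\Lambda/2$, \eqref{duh} and \eqref{kap} give $\Phi(\xi)=\lim_{t\to\infty}e^{t|\xi|^2}\hat\omega(t,\xi)=0$. Hence $\Phi\equiv0$. For real $\xi$ with $|\xi|^2\le3\Lambda/2$ we deduce, uniformly in $\xi$,
$$\hat\omega(t,\xi)=-e^{-t|\xi|^2}\int_t^\infty\Psi(s,\xi)\,ds=O(e^{-7\Lambda t/4}).$$
For $|\xi|^2\ge3\Lambda/2$ we have $|\xi|e^{-s|\xi|^2}\le Cs^{-1/2}e^{-5\Lambda s/4}$. By \eqref{duh}, the $L^2$ norm of $\hat\omega(t)$ over this region is at most
$$Ce^{-3\Lambda t/2}+C\int_{t_*}^t(t-s)^{-1/2}e^{-5\Lambda(t-s)/4}e^{-21\Lambda s/16}\,ds=O(e^{-5\Lambda t/4}).$$
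Thus $\|\omega(t)\|=O(e^{-5\Lambda t/4})$, against the definition of $\Lambda$. We conclude that $\beta<\infty$.

\medskip\noindent
\textbf{Third step.} We expand \eqref{duh} at $\xi=0$, as is done in \cite{FM,GW}. Choose $b\in(\beta-\frac18,\beta)$ such that $\sigma=2b-1$ is not an integer, and let $J$ be the least non-negative integer greater than $\sigma$. By (L2) and \eqref{allm},
$$\|F(s)\|\le Cs^{-b-3/4},\qquad |\partial_\xi^\alpha\hat F(s,\xi)|\le\big\||x|^{|\alpha|}F(s)\big\|_1\le C_\alpha s^{|\alpha|/2-b}.$$
Consequently
\begin{equation}\label{Psi}
|\partial_\xi^\alpha\Psi(s,\xi)|\le C_\alpha\,s^{(|\alpha|-\sigma)/2-1}(1+\sqrt s\,|\xi|)^{|\alpha|+1}e^{s|\xi|^2}.
\end{equation}
The Taylor coefficients of $\Psi$ at $\xi=0$ of order $j<\sigma$ are therefore integrable on $[t_*,\infty)$. For $0\le j<\sigma$, let $Q_j$ be the homogeneous Taylor polynomial of degree $j$ of $e^{t_*|\xi|^2}\hat\omega(t_*,\xi)$, plus the integral over $[t_*,\infty)$ of that of $\Psi(s,\xi)$. Both functions are orthogonal to $\xi$, so $\xi\cdot Q_j=0$. We claim that
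\begin{equation}\label{expand}
\Big\|\hat\omega(t)-e^{-t|\xi|^2}\sum_{0\le j<\sigma}Q_j\Big\|=O(t^{-3/4-\sigma/2})=O(t^{-b-1/4}).
\end{equation}
Let $t\ge2t_*$. The part $s\in[t/2,t]$ of the integral in \eqref{duh} contributes to $\|\omega(t)\|$ at most
$$C\int_{t/2}^t(t-s)^{-1/2}\|F(s)\|\,ds=O(t^{-b-1/4}).$$
To the other terms of \eqref{duh} we apply Taylor's formula with remainder of order $J$. By \eqref{Psi}, the remainder is bounded by
$$Ct^{-\sigma/2}(\sqrt t\,|\xi|)^J(1+\sqrt t\,|\xi|)^{J+1}e^{t|\xi|^2/2}.$$
Extending the integral of the Taylor polynomial of degree $j<\sigma$ from $[t_*,t/2]$ to $[t_*,\infty)$ costs at most $Ct^{-\sigma/2}(\sqrt t\,|\xi|)^j$. Multiplied by $e^{-t|\xi|^2}$, these errors have $L^2$ norm $O(t^{-3/4-\sigma/2})$. This proves \eqref{expand}.

Since $b+\frac14>\beta$, the definition of $\beta$ shows that some $Q_j$ is non-zero. Let $Q=Q_n$ be the first one, and let $W,v$ be the fields associated with it in Proposition \ref{profile}. From \eqref{expand} we get $\beta=\frac34+\frac n2$. Set
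$$W_t(y)=t^{(n+3)/2}\omega(\sqrt t\,y,t),\qquad v_t(y)=t^{(n+2)/2}u(\sqrt t\,y,t).$$
By \eqref{expand}, $\|W_t-W\|=O(t^{-\ve_0})$ for some $\ve_0>0$. By \eqref{allm}, $\|\langle y\rangle^mW_t\|=O(t^{\ve})$ for all $m$ and all $\ve>0$. Interpolation and \eqref{sob} give
\begin{equation}\label{conv}
\|\langle y\rangle^m(W_t-W)\|\to0\quad\text{for all }m,\qquad \|v_t-v\|\to0 .
\end{equation}
As $v\ne0$, this proves \eqref{energy} with $k=n-1$.

For $h\in\HH_j$, scaling and \eqref{mdot} give
$$m_h(\omega(t))=t^{(j-n)/2}m_h(W_t),$$
$$\frac d{dt}m_h(\omega(t))=(j+1)\,t^{(j-2n-3)/2}\int(v_t\times W_t)\cdot\nabla h\,dy .$$
By \eqref{conv}, in case (i) of Proposition \ref{profile} the first expression is non-zero for large $t$, for some $h$ of degree $k+1$. In case (ii) the second expression is non-zero for large $t$, for some $h$ of degree $2L\le2k$.

In either case there is a least integer $\ell\ge1$ such that, for some $h\in\HH_\ell$, the function $m_h(\omega(t))$ does not vanish identically on $(T,\infty)$. It satisfies $\ell\le\max\{k+1,2k\}$, which is \eqref{lk}. By Lemma \ref{analytic}, the set $E$ of zeros of this function has no accumulation point in $(T,\infty)$. For $t\notin E$, Lemma \ref{multipole} applied to $\omega(t)$ gives $H_1=\dots=H_{\ell-1}=0$ and $H_\ell\ne0$. This is \eqref{tail}, and the proof is complete. \qed

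\end{document}
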